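\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\title[Velocity blow-up for the primitive equations]{Finite-time blow-up of the velocity for the 3D inviscid primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\dd{\mathrm{d}}
\def\eps{\varepsilon}
\def\id{\mathrm{id}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\div{\operatorname{div}}
\def\dist{\operatorname{dist}}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
In this paper, we construct smooth, unforced solutions of the three-dimensional inviscid primitive equations on a periodic channel whose horizontal velocity and pressure become unbounded in finite time. The solutions emanate from a steady shear flow. Their velocity grows like $(T-t)^{-\gamma}$ on one vertical line, for any prescribed small $\gamma>0$. Thus the dissipation-independent velocity bound behind the two-dimensional theory with fractional horizontal dissipation has no analogue in three dimensions.
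\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Large-scale motions of the ocean and the atmosphere are commonly described by the primitive equations, in which hydrostatic balance replaces the vertical momentum equation. At constant temperature, and with fractional horizontal dissipation, the three-dimensional system reads
\begin{equation}\label{eq:main}
\left\{\begin{array}{l}
\partial_t v+v\cdot\nabla v+w\partial_zv+\nabla p+\nu\Lambda_h^\alpha v=0,\\[3pt]
\div v+\partial_zw=0,\\[3pt]
\partial_zp=0.
\end{array}\right.
\end{equation}
We pose it on the channel
\[
\Omega\triangleq\{(x,z):\ x\in\T^2=\R^2/2\pi\mathbb Z^2,\ z\in[0,1]\},\qquad w|_{z=0}=w|_{z=1}=0.
\]
The unknowns are the horizontal velocity $v\in\R^2$, the vertical velocity $w$ and the pressure $p$. The operators $\nabla$, $\div$ and $\Lambda_h=(-\Delta)^{1/2}$ act in $x$, and $\nu\geq0$.

\vskip 1em
Global regularity for \eqref{eq:main} rests on bounds for $v$ that go beyond the energy. For smooth planar solutions, that is, solutions independent of $x_2$, both $\partial_zv_1$ and $v_2$ obey a maximum principle. Consequently
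\begin{equation}\label{eq:2D}
\|v(t)\|_{L^\infty}\leq C\big(\|v_0\|_{L^\infty}+\|\partial_zv_0\|_{L^\infty}\big)\qquad\text{for all }\nu\geq0,\ \alpha\in[0,2].
\end{equation}
Starting from these maximum principles, large-data global well-posedness in two dimensions with $\nu>0$ was proved by Abdo, Lin and Tan \cite{ALT} for $\alpha\geq\frac65$, by Tan and Ye \cite{TY} for $\alpha\geq\alpha_0\approx1.1108$, and by Lin and Tan \cite{LT} in the sharp range $\alpha>1$.

In three dimensions, vortex stretching destroys the proof of \eqref{eq:2D}. Cao and Titi \cite{CT} and Cao, Li and Titi \cite{CLT} obtained global regularity for $\alpha=2$, with and without vertical viscosity, from $L^q$ bounds on $v$. These bounds use both the viscosity and the fact that $p$ does not depend on $z$.

When $\nu=0$, the system is ill-posed in Sobolev spaces \cite{HN,Re}. It is locally well-posed for analytic data \cite{KTVZ} and for convex planar data \cite{Br,MW}. Singularities were found in \cite{CINT,Wo} and analyzed in \cite{CIL,CIQ}. These works use a planar reduction, so on the periodic channel the velocity stays bounded by \eqref{eq:2D}, and only derivatives can blow up. (The solutions linear in $x_1$ considered in \cite{CIL} are not periodic, and have no conserved finite energy.) This leaves a basic question, which also bears on any extension of \cite{ALT,LT,TY} to three dimensions:
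\begin{quote}
\emph{Does the hydrostatic structure by itself keep the velocity bounded, as it does for planar flows?}
\end{quote}

\vskip 1em
We show that it does not. We place the blow-up at time $t=0$, and write $|x|$ for the distance to the origin in $\T^2$.

\begin{theorem}\label{thm:main}
Let $\nu=0$. There exist $\gamma_0>0$ and $V_0\in C^\infty([0,1];\R^2)$ such that, for every $\gamma\in(0,\gamma_0)$, the system \eqref{eq:main} has a solution $(v,w,p)\in C^\infty(\Omega\times(-\infty,0))$ with the following properties.
\begin{enumerate}
\item As $t\to-\infty$, $v(t)$ converges to the shear flow $V_0(z)$ in every $C^k(\Omega)$.
\item For all $x\in\T^2$ and $t\in[-1,0)$,
\[
C^{-1}\big(|x|^{\frac1{1-\gamma}}+|t|\big)^{-\gamma}\leq\|v(x,\cdot,t)\|_{L^1_z}\leq\|v(x,\cdot,t)\|_{L^\infty_z}\leq C\big(|x|^{\frac1{1-\gamma}}+|t|\big)^{-\gamma}.
\]
\item $\displaystyle\limsup_{t\to0^-}\,|t|^{2\gamma}\big(\max_x p-\min_x p\big)>0$.
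\end{enumerate}
In particular, $\|v(t)\|_{L^\infty}$ is comparable to $|t|^{-\gamma}$, and $\|v(t)\|_{L^q}\to\infty$ for every $q\geq2(1-\gamma)/\gamma$.
\end{theorem}

\begin{remark}
To our knowledge, these are the first smooth, unforced, periodic solutions of \eqref{eq:main} whose horizontal velocity or pressure is unbounded in finite time. By (1), the initial data can be taken arbitrarily close to $V_0$ in $C^\infty$. The same blow-up occurs with Rayleigh friction ($\alpha=0$, $\nu>0$): consider $e^{-\nu t}v\big(x,z,(1-e^{-\nu t})/\nu\big)$.
\end{remark}

\begin{remark}
We do not settle global regularity in three dimensions for $\nu>0$ and $1<\alpha<2$. The theorem shows that a proof would have to draw its velocity bound from the dissipation, unlike in two dimensions. Our data are smooth but not analytic, and lie in the ill-posed regime. We make no claim of stability, and $\gamma_0$ is not explicit.
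\end{remark}

The idea of the proof is as follows. Hydrostatic instabilities are present at every horizontal scale. We place a small packet of unstable modes at each scale, timed to mature when the remaining time is comparable to its turnover time. Each packet slightly changes the vertical profile seen by the smaller scales. As a function of the logarithm of the scale, the profile then solves a control system, in which the packet amplitudes are the controls. We design a feedback under which the profile keeps its shape while its size grows exponentially. This uses waves in all horizontal directions, and a Lie bracket that supplies the vortex stretching absent from planar flows. A fixed point argument then produces an exact solution.

Several ingredients come from earlier work. Singular solutions of an ill-posed equation were built from its unstable modes by Duchon and Robert \cite{DR} and by Caflisch and Orellana \cite{CO}, for vortex sheets. Those solutions stay near one background, whereas here the background must grow without bound. Cascades in which each scale amplifies the next appear in \cite{CMZ,ABC}. Layer coordinates are classical \cite{Br}, and Baradat \cite{Ba} used them for unstable profiles that are measures. Lie brackets are a standard tool in the control of fluids; see \cite{AS}.

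\vskip 1em
Section \ref{sec:prelim} contains the layer formulation, the unstable modes and the linear estimates. Section \ref{sec:control} solves the control problem. Section \ref{sec:apriori} gives the nonlinear a priori bounds, and Section \ref{sec:proof} proves Theorem \ref{thm:main}.

\subsection*{Notations}
The velocity variable is $a\in\R^2$, with polar coordinates $(r,\vartheta)$. For a vector field $b(a)$, we write its flow as $\dot r=b^r$, $\dot\vartheta=b^\vartheta$. An object is \emph{symmetric} if it is invariant under both coordinate reflections. A bar denotes integration over a label $\theta\in[0,1]$. Constants $C$ never depend on $\gamma$.

\section{Preliminaries}\label{sec:prelim}
\subsection{Layer coordinates}
Suppose that $u(x,t,\theta)$, $h(x,t,\theta)>0$ and $p(x,t)$ are smooth and satisfy
\begin{equation}\label{eq:layer}
\partial_tu+u\cdot\nabla u+\nabla p=0,\qquad\partial_th+\div(hu)=0,
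\end{equation}
together with $\overline h=1$. Put $Z=\int_0^\theta h\,\dd\theta'$. By the chain rule, the formulas
\begin{equation}\label{eq:euler}
v(x,Z,t)=u,\qquad w(x,Z,t)=\partial_tZ+u\cdot\nabla Z
\end{equation}
define a smooth solution of \eqref{eq:main} with $\nu=0$. The boundary conditions hold because $Z=0$ at $\theta=0$ and $Z=1$ at $\theta=1$.

\subsection{Unstable modes}
A \emph{profile} is a nonzero finite positive measure $m$ on $\{|a|\leq2\}$. It records the distribution of velocities in a vertical column. We identify proportional profiles, and let $\dist(m,m')$ be the Wasserstein-1 distance between their normalizations. An orientation-preserving diffeomorphism $\Psi$ acts on profiles by
\[
\int\varphi\,\dd(\Psi\cdot m)\triangleq\int(\varphi\circ\Psi)\det D\Psi\,\dd m.
\]
For $e=(\cos\beta,\sin\beta)$ and $\Im c>0$, the dispersion function is
\[
D_m(c,e)\triangleq\int\frac{\dd m(a)}{(c-e\cdot a)^2}.
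\]

Our reference profile is $m_*\triangleq\kappa^3\delta_0+m^\circ$, where $m^\circ$ is the uniform probability measure on the unit circle. The small absolute constant $\kappa>0$ is fixed in Lemma \ref{lem:bracket}. We use the expansion
\begin{equation}\label{eq:log}
\log(c-r\cos\beta)=\log\frac{c+R}2-2\sum_{n\geq1}\frac{\zeta^n}n\cos n\beta,\qquad R=\sqrt{c^2-r^2},\quad\zeta=\frac r{c+R},
\end{equation}
with $\Im R>0$. It gives $c^2D_{m_*}=\kappa^3+\varsigma^3$, where $\varsigma=c/\sqrt{c^2-1}$. The map $c\mapsto\varsigma$ is conformal from the upper half-plane onto $\{\Re\varsigma>0\}\setminus[1,\infty)$. Hence $D_{m_*}$ has exactly two zeros, $c_*$ and $-\overline{c_*}$, and at $c_*$
\begin{equation}\label{eq:root}
\varsigma=\kappa e^{-i\pi/3},\qquad c_*=\kappa e^{i\pi/6}+O(\kappa^3),\qquad\partial_cD_{m_*}=3i+O(\kappa^2).
\end{equation}
Set $\sigma\triangleq\frac12\Im c_*$. For $m$ near $m_*$, the function $D_m(\cdot,e)$ has a unique zero $c_m(e)$ near $c_*$. It depends smoothly on $(m,e)$, and $\Im c_m\geq\frac32\sigma$.

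A \emph{control} $g(\beta)$ is a finite complex linear combination of the functions $\cos n\beta$ with $n$ even. It generates the vector field
\begin{equation}\label{eq:X}
X_g[m](a)\triangleq\nabla_a\Re\frac1{2\pi}\int_0^{2\pi}g(\beta)\log\big(c_m(e)-e\cdot a\big)\,\dd\beta,
\end{equation}
which is smooth on $\R^2$, and symmetric if $m$ is. The rate at which a symmetric field $b$ deforms $m_*$ is measured by the pair of functions of $\vartheta$
\[
\mathcal Jb\triangleq\big(b^r|_{r=1},\ \partial_rb^r|_{r=1}-\div b(0)\big).
\]

\begin{lemma}\label{lem:onto}
For each even $n\geq0$, the map $g\mapsto\mathcal JX_g[m_*]$ is a real-linear bijection from $\mathbb C\cos n\beta$ onto $\R^2\cos n\vartheta$.
\end{lemma}

\begin{proof}
Let $c=c_*$. For $n>0$, \eqref{eq:log} shows that the fields in question are $\nabla\big(\Re(A\zeta^n)\cos n\vartheta\big)$ with $A\in\mathbb C$. We have $r\partial_r\zeta=c\zeta/R$ and $r\partial_r(c/R)=(c/R)^3-c/R$. So, with $A_1=nA\varsigma\zeta^n|_{r=1}$,
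\begin{equation}\label{eq:Jn}
\mathcal JX_g=\big(\Re A_1,\ \Re[A_1(n\varsigma+\varsigma^2-2)]\big)\cos n\vartheta.
\end{equation}
This is bijective because $\Im(n\varsigma+\varsigma^2)<0$.

For $n=0$, the fields are $b=\nabla\Re(A\log(c+R))$, and
\begin{equation}\label{eq:radial}
rb^r=\Re\big(A(1-c/R)\big),\qquad\div b=-\Re(Ac/R^3).
\end{equation}
The first component of $\mathcal Jb$ is $\Re(A(1-\varsigma))$, and the sum of the two components is $(1+\kappa^3)\Re(Ac^{-2})$. These are independent, since $c^{-2}/(1-\varsigma)=-\varsigma^{-1}-\varsigma^{-2}$ is not real.
\end{proof}

In particular, there is a constant control $g_0$ such that $\mathcal JX_{g_0}[m_*]=(1,-1)$. The dilation field $a$ has the same value of $\mathcal J$. By \eqref{eq:radial},
\begin{equation}\label{eq:g0}
\mathcal J\big(X_{g_0}[m_*]-a\big)=0,\qquad\div X_{g_0}[m_*](0)=0.
\end{equation}

\subsection{Useful inequalities}
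In this subsection $\gamma$ is small, and constants depend only on $\kappa$ and the displayed indices. We work with functions that are periodic and holomorphic in $y$ on the cone
\[
\mathcal D\triangleq\{Y=(y,t)\in\mathbb C^2\times(-\infty,0):\ |\Im y|<\sigma|t|\}.
\]
Write $d\triangleq\sigma|t|-|\Im y|$ and $\rho\triangleq|t|+|\Re y|$, with $|\Re y|$ measured on $\T^2$.

To normalize the size of the velocity, we use the coordinates $x=\Xi(y,t)$ given by
\[
\Xi_i\triangleq y_i+(U-1)\sin y_i,\qquad U\triangleq\Big(t^2+4\sin^2\frac{y_1}2+4\sin^2\frac{y_2}2\Big)^{-\gamma\chi_0(t)/2}.
\]
Here $\chi_0$ is a smooth cutoff, equal to $1$ for $|t|\leq1$ and to $0$ for $|t|\geq2$. As $\sigma$ is small, the real part and the modulus of the bracket are comparable to $\rho^2$ for $|t|\leq2$. Thus $|U|$ is comparable to $\max(1,\rho^{-\gamma})$, and differentiation gives
\begin{equation}\label{eq:Xi}
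\begin{gathered}
|U^{-1}D\Xi-I|+|U^{-1}\partial_t\Xi|\leq C\gamma,\\
|\nabla_{y,t}\log U|+|\nabla_{y,t}(U^{-1}D\Xi)|+|\nabla_{y,t}(U^{-1}\partial_t\Xi)|\leq C\gamma/\rho.
\end{gathered}
\end{equation}
Each $\Xi(\cdot,t)$ is a local diffeomorphism of $\T^2$ of degree one, hence a diffeomorphism. On $\mathcal D$, the symbol $\nabla_x$ means $(D\Xi)^{-\top}\nabla_y$.

Let $\Delta_j$, $j\geq0$, be Littlewood--Paley projections on the nonzero frequencies in $y$. Put $Y^j\triangleq(\Re y,t-2^{-j})$. For $f$ measurable in $t$, define the norm of two-microlocal type
\[
\|f\|\triangleq\sup_{j,\,Y\in\mathcal D}\frac{|\Delta_jf(Y)|}{W_j(Y)},\qquad W_j(Y)\triangleq U(Y^j)^2\big(1+2^j\rho(Y)\big)^{-1/2}.
\]
Note that $W_j(Y')\leq C(1+2^j|Y-Y'|)W_j(Y)$.

We call an operator $Kf(t)=\int_{-\infty}^0k(D_y,t-t')f(t')\,\dd t'$ \emph{admissible} if
\[
|\partial_\xi^nk(\xi,t)|\leq C_n|\xi|^{1-|n|}e^{\sigma|\xi|(t-|t|/2)}\qquad\text{for every multi-index }n.
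\]

\begin{lemma}\label{lem:kernel}
If $K$ is admissible, then for every $n$,
\begin{equation}\label{eq:kernel}
|\Delta_jKf(Y)|\leq C_n\sup_{Y'\in\mathcal D}\big(1+2^j|Y-Y'|\big)^{-n}|\Delta_jf(Y')|.
\end{equation}
In particular, $\|Kf\|\leq C\|f\|$. Moreover, there is $c_1>0$ such that for $n\geq1$,
\begin{equation}\label{eq:grad}
|\nabla_y^nf|\leq C_n\|f\|\,|U|^2\rho^{-1/2}d^{1/2-n}e^{-c_1d}.
\end{equation}
\end{lemma}

\begin{proof}
For $t'>t$, evaluate $f(t')$ on the slice with imaginary part $(t'/t)\Im y$. This multiplies the symbol by at most $e^{\sigma|\xi||t-t'|}$. For $t'<t$, split the frequencies into finitely many sectors $\xi\cdot e\geq\frac34|\xi|$, and use the slice with imaginary part $\Im y-\sigma(t-t')e$. This multiplies the symbol by $e^{-\sigma(t-t')\xi\cdot e}$.

In both cases the slice lies in $\mathcal D$. The new symbol is bounded by $C|\xi|e^{-\sigma|\xi||t-t'|/4}$, with corresponding bounds on its derivatives. At frequency $2^j$, its space-time kernel is therefore $O\big(2^{3j}(1+2^j|Y-Y'|)^{-n}\big)$ for every $n$. This proves \eqref{eq:kernel}.

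The same sector argument with a shift of length $d/2$ gives $|\nabla_y^n\Delta_jf|\leq C_n2^{jn}e^{-2c_12^jd}W_j\|f\|$. Since $W_j\leq C|U|^2(2^j\rho)^{-1/2}$, summing over $j$ yields \eqref{eq:grad}.
\end{proof}

For a normalized profile $m$, let $T_m(e)=\int(e\cdot a)^2\dd m$ and
\begin{equation}\label{eq:L}
L_m(c,e)\triangleq(c^2-T_m)D_m=1+\int\Big(\frac{2e\cdot a}{c-e\cdot a}+\frac{(e\cdot a)^2-T_m}{(c-e\cdot a)^2}\Big)\dd m.
\end{equation}
Let $\mathcal L_m$ be the causal operator that multiplies $e^{i\xi\cdot y-i|\xi|ct}$ by $L_m(c,\xi/|\xi|)$ when $\Im c>0$.

\begin{lemma}\label{lem:inverse}
The operator $\mathcal L_m-\mathcal L_{m'}$ is admissible, with constants $O(\dist(m,m'))$. There is an operator $\mathcal P$ such that $\mathcal P-I$ is admissible and $\mathcal L_{m_*}\mathcal Pf=f$ for all mean-zero $f$ with $\|f\|<\infty$.
\end{lemma}

\begin{proof}
The symbols $(c-e\cdot a)^{-1}$ and $(c-e\cdot a)^{-2}$ have the kernels $-i|\xi|e^{-it\xi\cdot a}\mathbf 1_{t>0}$ and $-|\xi|^2te^{-it\xi\cdot a}\mathbf 1_{t>0}$. These kernels and their $a$-derivatives are admissible, which gives the first claim.

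The function $1/L_{m_*}-1$ is holomorphic for $0<\Im c<2\sigma$, and is $O(|c|^{-2})$ at infinity. Let $\mathcal P-I$ have the kernel
\[
k(\xi,t)=\frac{|\xi|}{2\pi}\int_{\Im c=\sigma}\Big(\frac1{L_{m_*}(c)}-1\Big)e^{-i|\xi|ct}\,\dd c.
\]
Move the contour to $\Im c=\sigma/2$ for $t>0$, and to $\Im c=3\sigma/2$ for $t<0$. This proves admissibility, the derivatives in $\xi$ being handled by integration by parts in $c$. Finally, extend $\widehat f(\xi,t)$ by zero to $t>0$. Then $e^{-\sigma|\xi|t}\widehat f$ is bounded, and the identity follows from the convolution theorem and the causality of $\mathcal L_{m_*}$.
\end{proof}

\section{Profiles that grow without changing shape}\label{sec:control}
By \eqref{eq:g0}, the control $g_0$ dilates $m_*$. However, the profile of a continuous velocity has connected support. We must join the atom to the circle, and keep the mass of the joining piece small for all time. We must also absorb small errors for all time. Both tasks are done by a field that preserves $m_*$ and squeezes the plane towards the $a_1$-axis.

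For fields $X,X'$ of the form \eqref{eq:X}, let $d_X$ denote the derivative at $\lambda=0$ along $(\id+\lambda X)\cdot m$. Thus
\begin{equation}\label{eq:dc}
d_Xc_m=-\frac1{\partial_cD_m}\int\div\Big(\frac X{(c_m-e\cdot a)^2}\Big)\dd m.
\end{equation}
Define $[X,X']\triangleq X\cdot\nabla X'-X'\cdot\nabla X+d_XX'-d_{X'}X$.

\begin{lemma}\label{lem:bracket}
If $\kappa$ is small enough, there are controls $g_1,g_2,g_3$ such that, at $m=m_*$, the field $B\triangleq[X_{g_1},X_{g_2}]+X_{g_3}$ satisfies
\[
\mathcal JB=0,\qquad\div B(0)=0,\qquad B^\vartheta=-\chi(r)\sin2\vartheta,\quad\text{with }\chi>0\text{ on }[0,2].
\]
\end{lemma}

\begin{proof}
Let $c=c_*$. Choose the controls so that, at $m_*$, the fields $X=X_{g_1}$, $X'=X_{g_2}$ and $X_{g_3}$ have the potentials
\[
\Re\big(-2\sqrt3\,i\kappa^2\log(c+R)\big),\qquad\tfrac12\Re(A\zeta^2)\cos2\vartheta,\qquad\tfrac12\Re(A'\zeta^2)\cos2\vartheta,
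\]
where $A,A'=O(1)$. Then $\div B$ is a function of $r$ times $\cos2\vartheta$, so it vanishes at the origin. Near $r=1$, the function $\zeta^2$ is analytic in $c/r$, and
\begin{equation}\label{eq:zeta}
\zeta^2=-1-2ic/r+2c^2/r^2+O(c^3).
\end{equation}

By \eqref{eq:root} and \eqref{eq:radial}, $\div X(0)=3+O(\kappa^2)$, while $X$ and its derivatives are $O(\kappa^3)$ near $r=1$. Also $\kappa^3/c^2=-ic+O(\kappa^3)$. Hence \eqref{eq:dc} gives $d_Xc=c+O(\kappa^3)$.

The atom does not contribute to $d_{X'}c$. The circle contributes $O(\kappa)\cos2\beta$. Indeed, $\mathcal JX'=O(\kappa)$, and by \eqref{eq:log} the $\vartheta$-average of $(c-e\cdot a)^{-2}\cos2\vartheta$ is $\frac12\partial_c^2(\zeta^2)\cos2\beta$. Therefore
\[
B=X\cdot\nabla X'-X'\cdot\nabla X+\tfrac12\nabla\Big(\Re\big[(Ac+O(\kappa^3))\partial_c(\zeta^2)+A'\zeta^2\big]\cos2\vartheta\Big).
\]
By \eqref{eq:zeta}, we have $\mathcal JB=O(\kappa^3)$ provided that
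\[
\Re\big(i(A+A')e^{i\pi/6}\big)=\Re\big((2A+A')e^{i\pi/3}\big)=0.
\]
Two solutions $(A,A')$ of these equations are
\[
\mathsf A_1=e^{-i\pi/6}(1,-2),\qquad\mathsf A_2=e^{i\pi/6}(1,-1).
\]
The inverse of \eqref{eq:Jn} for $n=2$ has norm $O(\kappa^{-2})$. So, starting from any fixed real combination of $\mathsf A_1$ and $\mathsf A_2$, a change of size $O(\kappa)$ in $A'$ achieves $\mathcal JB=0$.

It remains to find the sign of $\chi$. Put $F=\zeta^2/r^2=(c+R)^{-2}$. Then
\[
\chi=\Re\big[A(X^r\partial_rF+c\partial_cF)+A'F\big]+O(\kappa)|F|,\qquad\partial_rF=\frac{2rF}{R(c+R)},\quad\partial_cF=-\frac{2F}R.
\]
Since $|R|\geq(\kappa+r)/C$, we may replace $c$ by $\kappa e^{i\pi/6}$ within the same error. Write $R=c\,le^{i\phi}$ and $c+R=c\,Le^{i\psi}$. As $r$ runs over $[0,\infty)$, $\phi$ runs over $[0,\pi/3)$, and
\[
l^2=\frac{\sin(\pi/3)}{\sin(\pi/3+2\phi)},\qquad L^2=1+l^2+2l\cos\phi,\qquad rX^r=\frac{2\sqrt3\,\kappa^2\sin\phi}l.
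\]
Thus the main term of $\chi/|F|$ for $\mathsf A_i$ is a function $\chi_i(\phi)$ that is independent of $\kappa$ and continuous on $[0,\pi/3]$. Substitution gives $\chi_2(0)=-3\cos(\pi/6)<0$ and
\begin{align*}
\chi_1&=\frac{2L}l\Big(\sin(\phi+\psi)-\frac{2\sqrt3\sin\phi}{lL^2}\sin\big(\phi+3\psi+\tfrac\pi3\big)\Big)\\
&\geq\frac{2\sin\phi}l\Big(1+2l\cos\phi-\frac{2\sqrt3}{lL}\Big),
\end{align*}
where we used $L\sin(\phi+\psi)=(1+2l\cos\phi)\sin\phi$.

For $\phi\leq\pi/6$ we have $l>0.9$, $2l\cos\phi>1.5$ and $L>\sqrt3$. For $\pi/6\leq\phi<\pi/3$ we have $l\geq1$, $2l\cos\phi>1$ and $L>\sqrt3$. In both cases the last bracket is positive. Also $\chi_1(\pi/3)=\sqrt3$. So $\chi_1>0$ on $(0,\pi/3]$ and $\chi_1(0)=0$. It follows that $\chi_1-\lambda_0\chi_2>0$ on $[0,\pi/3]$ for some small $\lambda_0>0$. Take the combination $\mathsf A_1-\lambda_0\mathsf A_2$, and then take $\kappa$ small.
\end{proof}

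From now on $\kappa$ is fixed. We consider the control system
\begin{equation}\label{eq:control}
\partial_\tau\Psi=\big(X_{g(\tau)}[m(\tau)]-\gamma_*a+E(\cdot,\tau)\big)\circ\Psi,\qquad\Psi(0)=\Psi_0,\qquad m(\tau)=\Psi(\tau)\cdot m_0.
\end{equation}
The term $-\gamma_*a$ rescales the profile, so a bounded $m(\tau)$ near $m_*$ corresponds to growth like $e^{\gamma_*\tau}$. The pair $(\Psi_0,E)$ is a disturbance. For $\eta_*>0$, let $\mathcal E$ be the set of symmetric pairs on $\{|a|\leq3\}$ with
\[
\|\Psi_0-\id\|_{W^{4,\infty}}\leq\eta_*,\qquad\|E\|_{L^\infty(0,\infty;W^{4,\infty})}\leq\eta_*,
\]
with the weak-$*$ topology.

\begin{proposition}\label{prop:control}
For every small $\delta>0$ there exist $\gamma_*,\eta_*>0$ and a smooth curve $V_0:[0,1]\to\R^2$, with symmetric profile $m_0=(V_0)_\#\dd\theta$, for which the following holds. To each $(\Psi_0,E)\in\mathcal E$ one can assign controls $g(\tau)$ such that the solution of \eqref{eq:control} satisfies
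\[
\dist(m(\tau),m_*)\leq2\delta,\qquad\operatorname{supp}m(\tau)\subset\{|a|\leq\tfrac32\},\qquad\forall\,\tau\geq0.
\]
The controls have bounded degree and size, $g(0)=0$, and $(g,m)$ is Lipschitz in $\tau$, all uniformly on $\mathcal E$. Locally uniformly in $\tau$, $(g,m)$ depends continuously on $(\Psi_0,E)$. In each interval $[k,k+1]$, the control passes through a fixed positive multiple of $g_1$.
\end{proposition}

\begin{proof}
In this proof $C$ and $O(\cdot)$ depend only on $\kappa$. We choose a large integer $N$, then any sufficiently small $\delta$, and finally a small $\lambda>0$. Put
\[
\eta=\delta/N,\qquad\gamma_1=\tfrac12\min_{[0,2]}\chi,\qquad\gamma_*=\lambda\gamma_1,\qquad\eta_*=\lambda^2.
\]

\emph{Step 1: the curve.} The curve $V_0$ runs along the diameter from $(1,0)$ to $(-1,0)$, and then once around the unit circle. Before the parameter interval is rescaled to $[0,1]$, it rests at the origin for a time $\kappa^3$, crosses the rest of the diameter very quickly, and has speed $2\pi$ on the circle. It slows down to infinite order at $(\pm1,0)$, in a symmetric way. Near each end $\theta_0$ of the resting interval we take $|V_0|=e^{-1/|\theta-\theta_0|}$. In this way we arrange that
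\[
m_0=m^\circ+m^-+m^\bullet.
\]
Here $m^-$ is $\kappa^3\delta_0$ plus a density $n\leq\eta/r$ on the diameter, of mass at most $\eta$. The measure $m^\bullet$ has mass at most $\eta$, and is supported within distance $\eta$ of $(\pm1,0)$.

We transport the three pieces separately. The image of $m^\circ$ is a measure $\mu(\vartheta)\dd\vartheta$ on a graph $r=1+H(\vartheta)$. The image of $m^-$ lies on the $a_1$-axis, and we denote its mass by $\mathsf M$. Let
\[
\ell\triangleq\log\frac{\mathsf M}{2\pi\kappa^3\mu(\pi/2)}.
\]
At $\tau=0$, the quantities $H$, $H'$, $\log(2\pi\mu)$ and $\ell$ are $O(\eta)$.

\emph{Step 2: the feedback.} Set $b[m]=B[m]+\gamma_1(X_{g_0}[m]-a)$ and $b_*=b[m_*]$. Then $\mathcal Jb_*=0$ and $\div b_*(0)=-2\gamma_1$.

Suppose that, at the integer times up to $k$, the profile is within $\delta$ of $m_*$ and supported in $\{r\leq\frac54\}$, and that $|\ell|\leq\delta$. Write $m_k,\ell_k$ for the values at time $k$. By Lemma \ref{lem:onto}, there is a control $\tilde g_k$ of size at most $C_N\delta$ such that
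\[
\mathcal JX_{\tilde g_k}[m_*]=(0,\ell_k)-\Pi_N\mathcal Jb[m_k],
\]
where $\Pi_N$ keeps the harmonics of order at most $N$. On $[k,k+1]$ we apply five consecutive smooth pulses, with time integrals
\[
\sqrt\lambda\,g_1,\qquad\sqrt\lambda\,g_2,\qquad-\sqrt\lambda\,g_1,\qquad-\sqrt\lambda\,g_2,\qquad\lambda(g_3+\gamma_1g_0+\tilde g_k).
\]

The map $\Phi\mapsto X_g[\Phi\cdot m_k]\circ\Phi$ is a smooth vector field near the identity in the Banach space $C^3(\{|a|\leq2\})$. By the commutator formula for flows, the flow map of \eqref{eq:control} from $k$ to $k+1$ is
\[
\id+\lambda\big(b[m_k]+X_{\tilde g_k}[m_k]\big)+O(\lambda^{3/2})\qquad\text{in }C^3.
\]
At intermediate times it is $\id+O(\sqrt\lambda)$, so it suffices to study integer times.

Interpolate linearly between the identity and this map. It then becomes the flow, over a time interval of length $\lambda$, of a symmetric time-dependent field $b$. Since $b[m_k]-b_*=O(\delta)$ in every $C^n$, this field satisfies
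\begin{equation}\label{eq:b}
\|b-b_*\|_{C^3}\leq C_N\delta,\qquad\|\mathcal Jb-(0,\ell_k)\|_{C^1}\leq C\delta/N+C_N\delta^2+C\sqrt\lambda\leq C\eta.
\end{equation}
We concatenate these flows, and use a dot for differentiation along them. We write $o(1)$ for quantities bounded by $C_N\delta$. By symmetry, $b^\vartheta=-\tilde\chi\sin2\vartheta$, where $\tilde\chi=\chi+o(1)$ in $C^1$ near the circle.

\emph{Step 3: the circle.} It suffices to consider $0<\vartheta\leq\pi/2$. By \eqref{eq:b},
\[
\dot H=b^r=(-2\gamma_1+o(1))H+O(H^2+\eta).
\]
So $|H|\leq C\eta$. The slope satisfies
\[
(H')^{\textstyle\cdot}=\partial_\vartheta b^r+\big(\partial_rb^r-\partial_\vartheta b^\vartheta-H'\partial_rb^\vartheta\big)H'.
\]
Put $S=H'\sin\vartheta$. On the graph we have $\partial_\vartheta b^r=O(\eta)$, $\partial_rb^r=-2\gamma_1+o(1)$, and
\[
H'\partial_rb^\vartheta=O(|S|\cos\vartheta),\qquad b^\vartheta\cot\vartheta-\partial_\vartheta b^\vartheta=-2\tilde\chi\sin^2\vartheta+o(1).
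\]
Hence $|S|^{\textstyle\cdot}\leq C\eta-\gamma_1|S|+CS^2$, and so $|S|\leq C\eta$. In particular the curve remains a graph.

The density satisfies
\[
(\log\mu)^{\textstyle\cdot}=G\triangleq r^{-1}\partial_r(rb^r)-H'\partial_rb^\vartheta.
\]
From \eqref{eq:b} and the bounds on $H$ and $S$,
\begin{equation}\label{eq:G}
G=\div b(0)+\ell_k+O(\eta),\qquad|G(\vartheta)-G(\pi/2)|\leq C\eta\cos\vartheta.
\end{equation}
For $\vartheta\leq\pi/4$, the second estimate follows from the first. For $\vartheta\geq\pi/4$, it holds because the first term of $G$ has derivative $O(\eta)$ along the graph. Since $(\log\tan\frac\vartheta2)^{\textstyle\cdot}=-2\tilde\chi\cos\vartheta$, integration along trajectories gives
\[
\Big|\log\frac{\mu(\vartheta)}{\mu(\pi/2)}\Big|\leq C\eta\Big(1+\Big|\log\tan\frac\vartheta2\Big|\Big).
\]
Thus $\|\mu/\mu(\pi/2)-1\|_{L^1}\leq C\eta$.

\emph{Step 4: the diameter.} Let $\mathsf M_0$ be the mass of the atom. On the positive axis,
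\[
(\log\mathsf M_0)^{\textstyle\cdot}=\div b(0),\qquad(\log n)^{\textstyle\cdot}=b^r/r+\partial_\vartheta b^\vartheta.
\]
Set $\Gamma=\partial_\vartheta b^\vartheta-\div b(0)$. Then $\Gamma=-2\chi+2\gamma_1+o(1)\leq-\gamma_1$. By symmetry and the $C^3$ bound, $2b^r/r+\Gamma=O(r^2)$. Hence, for a small constant $r_0$,
\[
\Big(\log\frac{rn}{(r^2+r_0^2)\mathsf M_0}\Big)^{\textstyle\cdot}=\frac{r_0^2(2b^r/r+\Gamma)+r^2\Gamma}{r^2+r_0^2}\leq0.
\]
It follows that $rn\leq C\eta\mathsf M_0$. So the normalized image of $m^-$ is within $C\eta$ of $\delta_0$, and $(\log\mathsf M)^{\textstyle\cdot}=\div b(0)+O(\eta)$. Combined with \eqref{eq:G}, this gives $\ell_{k+1}=(1-\lambda)\ell_k+O(\lambda\eta)$. Therefore $|\ell_{k+1}|\leq C\eta$.

The points $(\pm1,0)$ are zeros of $b_*$, with linearization $\operatorname{diag}(-2\gamma_1,-2\chi(1))$. Small fixed discs around them are forward invariant under $b$, and $\div b\leq\div b(0)-\chi(1)$ in these discs. So the image of $m^\bullet$ stays in the discs and has mass at most $C\eta\mathsf M$.

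Altogether, $\dist(m_{k+1},m_*)+|\ell_{k+1}|\leq C\delta/N$, with $C$ independent of $N$ and $k$. Taking $N\geq C$ closes the induction.

Weak-$*$ convergence of the disturbances implies $C^3$ convergence of the flow maps over each unit interval, and $\tilde g_k$ is a continuous function of $\Psi(k)\in C^1$. This proves the continuous dependence. The other assertions hold by construction.
\end{proof}

\section{A priori bounds}\label{sec:apriori}
Fix a small $\delta$, depending only on $\kappa$ (see Section \ref{sec:proof}), and the objects of Proposition \ref{prop:control}. Constants may now depend on them. The remaining small parameter is $\eps\triangleq\gamma/\gamma_*$.

Let $\mathcal B$ be the set of functions $f$ on $\mathcal D$ with $\|f\|\leq\eps^{3/2}$ that are symmetric, have mean zero, and are real for real $y$. Take $(f,\Psi_0,E)\in\mathcal B\times\mathcal E$, and let $(g,m)$ be given by Proposition \ref{prop:control}.

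Fix $\psi\in C_c^\infty(-1,1)$ with integral one. For $s\geq0$, define the wave packet
\[
P_s(y,t)\triangleq-\frac1{2\pi}\Re\sum_{\xi\in\mathbb Z^2\setminus0}\frac{\psi(\log|\xi|-s)}{|\xi|^2}\,g(\eps s,\beta)\exp\big(i\xi\cdot y-i|\xi|c_{m(\eps s)}(e)t\big),
\]
where $\xi=|\xi|e$. The real part is taken for real $y$ and then extended holomorphically. Our pressure is
\begin{equation}\label{eq:p}
p\triangleq\eps\int_0^\infty e^{2\gamma s}P_s\,\dd s+\mathcal Pf.
\end{equation}
Since $c_m$ is a zero of $D_m$ with $\Im c_m\geq\frac32\sigma$, Poisson summation gives
\begin{equation}\label{eq:packet}
\mathcal L_{m(\eps s)}P_s=0,\qquad|P_s|\leq C_n(1+e^s\rho)^{-n}\ \text{ on }\mathcal D,\qquad\|p\|\leq C\eps.
\end{equation}

We first show that the particles that fall into the origin obey \eqref{eq:control}, with a new and much smaller disturbance. For $t\in[-1,0)$ we write $s=\log(1/|t|)$.

\begin{lemma}\label{lem:slow}
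There is a symmetric pair $(\Psi_0',E')$ with
\[
\|\Psi_0'-\id\|_{W^{4,\infty}}\leq C\eps,\qquad\|E'\|_{L^\infty W^{4,\infty}}\leq C\eps^{1/2},
\]
that has the following property. Let $a(\tau)$ solve
\[
\partial_\tau a=X_{g(\tau)}[m(\tau)](a)-\gamma_*a+E'(a,\tau),\qquad a(0)=\Psi_0'(V).
\]
As long as $|a|\leq3$, the curve $\mathsf x(t)=-|t|^{1-\gamma}a(\eps s)$ solves $\ddot{\mathsf x}=-\nabla_xp(\mathsf x,t)$. Its continuation to $t\leq-1$ has velocity tending to $V$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Let $\Pi(a,s)$ be $|t|^{2\gamma}$ times the pressure at $x=-|t|^{1-\gamma}a$. For $|a|\leq4$, this point has the coordinate $y=t(a+O(\eps))$, where the error is measured in any $C^n$. We claim that
\begin{equation}\label{eq:Pi}
\big\|\eps^{-1}\nabla\Pi(\cdot,s)-X_{g(\eps s)}[m(\eps s)]\big\|_{C^n(|a|\leq4)}\leq C_n\eps^{1/2}.
\end{equation}

By \eqref{eq:grad}, the term $\mathcal Pf$ contributes $O(\eps^{1/2})$. In $P_{s'}$, replace the sum by an integral over $\R^2$. By Poisson summation and $g(0)=0$, the error in $C^n$ is $O(\eps s'e^{-s'})$. Extend $(g,m)$ by $(0,m(0))$ to negative times. The $a$-derivatives of the packet with index $s'$ are $O(e^{-|s-s'|})$. So freezing $g$, $m$ and $e^{2\gamma s'}$ at $s'=s$ costs $O(\eps)$. After integration in $s'\in\R$, what remains is
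\[
-\frac1{2\pi}\Re\int_0^{2\pi}g\int_0^\infty\nabla_ae^{ik(c_m(e)-e\cdot a)}\,\frac{\dd k}k\,\dd\beta=X_g[m].
\]
This proves \eqref{eq:Pi}.

In the variables $(a,s)$, Newton's law becomes
\[
\partial_s^2a-(1-2\gamma)\partial_sa=-\eps\mathsf F,\qquad\mathsf F=\eps^{-1}\nabla\Pi-\gamma_*(1-\gamma)a.
\]
Multiply $\mathsf F$ by a radial cutoff that equals one on $|a|\leq3$ and vanishes for $|a|\geq4$. The resulting equation is satisfied by the flow $\Phi$ of $\partial_sa=\eps\mathsf b(a,s)$ if
\[
\mathsf b(a,s)=\int_0^\infty e^{-(1-2\gamma)s'}\mathsf F\big(\Phi_{s\to s+s'}(a),s+s'\big)\,\dd s'.
\]
For $\mathsf b$ in a fixed large ball of $L^\infty_sW^{5,\infty}$, we have $\|\Phi_{s\to s+s'}-\id\|_{W^{5,\infty}}\leq C\eps s'e^{C\eps s'}$. So the right-hand side preserves the ball and is a contraction in the supremum norm. By \eqref{eq:Pi}, the fixed point equals $X_g[m]-\gamma_*a+O(\eps^{1/2})$ in $W^{4,\infty}(|a|\leq3)$. This defines $E'$.

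For $t\leq-1$, all $x$-derivatives of $p$ on $\T^2$ are $O(\eps e^{-c_1\sigma|t|})$. Hence the velocity at $t=-\infty$ is $a(0)+O(\eps)$ in $W^{4,\infty}$, as a function of $a(0)$. Let $\Psi_0'$ be the inverse map.
\end{proof}

Let $\mathcal F\subset\mathcal B\times\mathcal E$ be the set on which $(\Psi_0',E')=(\Psi_0,E)$. On this set we can solve \eqref{eq:layer} in the whole cone.

\begin{lemma}\label{lem:layers}
On $\mathcal F$, the equations \eqref{eq:layer} have a solution on $\mathcal D$ with $(u,h)\to(V_0(\theta),1)$ as $d\to\infty$. It satisfies $|u|\leq2|U|$, the matrix $\nabla_xu$ is symmetric, and
\begin{equation}\label{eq:uh}
|\nabla_{y,t}(u/U)|+|\nabla_{y,t}\log h|\leq C\eps(\rho d)^{-1/2}e^{-c_1d/2}.
\end{equation}
At real points $Y$, the local profile $m_Y\triangleq\int h\,\delta_{u/U}\,\dd\theta$ satisfies
\begin{equation}\label{eq:local}
\dist\big(m_Y,\ m(\eps\log_+(1/\rho(Y)))\big)\leq C\eps.
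\end{equation}
\end{lemma}

\begin{proof}
We first note that $|\nabla_{y,t}\varphi|\leq(\rho d)^{-1/2}$ implies
\begin{equation}\label{eq:modulus}
|\varphi(Y)-\varphi(Y')|\leq C\log\Big(1+\Big(\frac{|Y-Y'|}{\min(\rho(Y),\rho(Y'))}\Big)^{1/2}\Big).
\end{equation}
To see this, move both points back in time by $|Y-Y'|$, and join them by a segment.

We use complex characteristics issuing from $t=-\infty$. Let $M=\nabla_xu$ and $D_t=\partial_t+\big((D\Xi)^{-1}(u-\partial_t\Xi)\big)\cdot\nabla_y$. Then
\[
D_tu=-\nabla_xp,\qquad D_tM=-M^2-\nabla_x^2p,\qquad D_t\log h=-\operatorname{tr}M.
\]
In particular $M$ is symmetric. By \eqref{eq:Xi} and \eqref{eq:grad}, $|\nabla_x^2p|\leq C\eps\rho^{-1/2}d^{-3/2}e^{-c_1d}$.

We argue by continuity in $t_1$ on the cones $\{|\Im y|<\sigma(t_1-t)\}$, $t_1<0$. The characteristics define a solution for very negative $t_1$, and it continues as long as they do not focus and are outgoing on the boundary. So it suffices to improve the bounds
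\begin{equation}\label{eq:boot}
|u|\leq3|U|,\qquad|M|\leq K\eps(\rho d)^{-1/2}e^{-c_1d}.
\end{equation}

These bounds imply \eqref{eq:uh} for $u/U$, with constant $CK$. As $u$ is real for real $y$, \eqref{eq:modulus} shows that the characteristic velocity has imaginary part $O(K\eps)$. So, after a time $t'$ along a backward characteristic, the depth is at least $d+\sigma t'/2$, and the value of $\rho$ is at least $(\rho+t')/C$. Integrating the equation for $M$, and using $d\leq\rho$, gives
\[
|M|\leq(C\eps+CK^2\eps^2)(\rho d)^{-1/2}e^{-c_1d}.
\]
This improves the second bound in \eqref{eq:boot} if $K$ is large and $\eps$ is small.

Now take the trajectory $\mathsf x$ of Lemma \ref{lem:slow} with $V=V_0(\theta)$. On $\mathcal F$ we have $a(\tau)=\Psi(\tau)(V)$, so $|a|\leq\frac32$ for all time. The difference $\dot{\mathsf x}-u(\mathsf x,t)$ solves a linear equation with coefficient $-M$ and vanishes at $-\infty$. It is therefore zero, and along the trajectory
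\begin{equation}\label{eq:ualong}
u/U=\Psi(\eps s)(V)+O(\eps).
\end{equation}
If $\rho(Y)\leq1$, use \eqref{eq:modulus} to compare $Y$ with the point of this trajectory at time $-\rho(Y)$. If $\rho(Y)>1$, integrate \eqref{eq:uh} in time from $-\infty$. In both cases $|u/U|\leq\frac32+CK\eps\leq2$. This closes the bootstrap.

Next, $D_t\nabla_x\log h=-M\nabla_x\log h-\nabla_x\operatorname{tr}M$. Cauchy's estimate bounds the source by $C\eps|U|^{-1}\rho^{-1/2}d^{-3/2}e^{-c_1d/2}$. Over a time $t'$, the propagator and the variation of $U$ are at most $C(1+t'/\rho)^{C\eps}$. Integration proves \eqref{eq:uh} for $\nabla_y\log h$. The time derivative follows from the equation.

Finally, the matrix $N=\partial_V\dot{\mathsf x}-M\partial_V\mathsf x$ satisfies $\dot N=-MN$, and $N\to I$ as $t\to-\infty$. Thus, along the trajectory,
\[
h=\det N=|t|^{-2\gamma}\big(1+O(\eps)\big)\det D\Psi(\eps s)(V).
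\]
Together with \eqref{eq:ualong} and the comparison just used, this proves \eqref{eq:local}.
\end{proof}

By \eqref{eq:modulus}, $h(y,t)=(1+O(\eps))h(\Re y,t)$. So $\overline h$ does not vanish on $\mathcal D$. Define the normalized stress and the residual
\[
T\triangleq\overline{hu\otimes u}\big/\overline h,\qquad\mathcal R\triangleq\Delta_y^{-1}\big[J\big(\Delta_xp+\partial_{x_i}\partial_{x_k}T_{ik}\big)\big],\qquad J=\det D\Xi.
\]
The expression in square brackets has mean zero in $y$.

\begin{lemma}\label{lem:residual}
On $\mathcal F$ we have $\|\mathcal R-f\|\leq C\eps^2+C_0\delta\|f\|$, where $C_0$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
Fix $j$ and $Y=(y,t)$. We freeze the coefficients at the real point $Y^j$. Set
\begin{gather*}
U_0=U(Y^j),\qquad a(\theta)=u(Y^j,\theta)/U_0,\qquad\tilde m=m_{Y^j},\\
\omega=(1+2^j\rho(Y))^{-1/2},\qquad\langle Y'\rangle=1+2^j|Y'-Y|.
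\end{gather*}
Call a function of $Y'\in\mathcal D$ \emph{small} if it is a constant of size $O(\eps)$ plus a function bounded by
\[
C\eps\omega\langle Y'\rangle^C\big(1+(2^j\rho(Y'))^{-1/100}\big).
\]

\emph{Step 1: small quantities.} Apply \eqref{eq:modulus} with base point $(y,t-2^{-j})$, together with \eqref{eq:Xi} and \eqref{eq:uh}. It shows that the following functions are small, uniformly in $\theta$:
\[
u'=\frac u{U_0}-a,\qquad h'=\frac h{h(Y^j)}-1,\qquad\frac{\overline h(Y^j)}{\overline h}-1,\qquad\frac{D\Xi}{U_0}-I,\qquad\frac{\partial_t\Xi}{U_0}.
\]
So is $P=p/U_0^2$, after a function of time is subtracted. Indeed, the blocks with $i\geq j$ sum to at most $C\eps\sum_{i\geq j}W_i/U_0^2$. The sum of the blocks with $i<j$ has gradient at most $C\eps\sum_{i<j}2^iW_i/U_0^2\leq C\eps2^j\omega\langle Y'\rangle^C$. From this low-frequency part we subtract its value at $\big(\Re y+i\min(1,t'/t)\Im y,\,t'\big)$.

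We write $q$ for any function such that
\[
|\Delta_jq(Y')|\leq C\eps^2\omega\langle Y'\rangle^C\qquad\text{for all }Y'\in\mathcal D.
\]
A product of between two and ten small functions is of this type. This is because $\Delta_j$ annihilates constants, and $\rho^{-1/10}$ is locally integrable on each slice. By \eqref{eq:kernel}, admissible operators preserve this class. So do smooth Fourier multipliers in $y$ of order zero.

\emph{Step 2: the layers.} Since $\nabla_xu$ is symmetric, \eqref{eq:layer} can be written as
\begin{gather*}
\partial_tu'+U_0\div_x\big(u'\otimes a+(P+\tfrac12u'\cdot u')I\big)=0,\\
\partial_th'+U_0\div_x(h'a+u'+h'u')=0.
\end{gather*}
In the coordinates $y$, a conservation law $\partial_tF+\div_xG=0$ becomes
\[
\partial_t(JF)+\div_y\big(J(D\Xi)^{-1}(G-F\partial_t\Xi)\big)=0.
\]
Therefore
\begin{gather*}
(\partial_t+a\cdot\nabla_y)u'+\nabla_yP=\partial_tq+\div_yq,\\
(\partial_t+a\cdot\nabla_y)h'+\div_yu'=\partial_tq+\div_yq.
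\end{gather*}
Integrate the $j$-th block from $t=-\infty$, where it decays exponentially on each fixed slice. The operator $\nabla_y(\partial_t+a\cdot\nabla_y)^{-1}$ is admissible. Denoting operators by their symbols as in \eqref{eq:L}, we obtain
\begin{equation}\label{eq:linear}
u'=\frac e{c-e\cdot a}P+q,\qquad h'=\frac1{(c-e\cdot a)^2}P+q.
\end{equation}

\emph{Step 3: the stress.} Let $\mathbb E$ be the average in $\theta$ with weight $h(Y^j,\theta)$. Up to a constant,
\[
T/U_0^2=\mathbb E\big[h'\,(a\otimes a-\mathbb E[a\otimes a])+a\otimes u'+u'\otimes a\big]+q.
\]
Put $\mathsf S=PI+T/U_0^2-\mathbb E[a\otimes a]$. The chain rule, in its adjoint form, gives
\[
J\partial_{x_i}\partial_{x_k}\mathsf S_{ik}=\partial_{y_l}\partial_{y_n}\big(J\,\partial_{x_i}y_l\,\partial_{x_k}y_n\,\mathsf S_{ik}\big)-\partial_{y_l}\big(J\,(\partial_{x_i}\partial_{x_k}y_l)\,\mathsf S_{ik}\big).
\]
By \eqref{eq:Xi}, the first coefficient is $\delta_{il}\delta_{kn}$ plus a small function, and the second is $O(\eps/\rho)$. The operator $\Delta_y^{-1}\partial_y$ gains a factor $2^{-j}$, and $\rho^{-11/10}$ is locally integrable in two dimensions. Hence the last term contributes a $q$ to $\mathcal R/U_0^2$. Inserting \eqref{eq:linear} and comparing with \eqref{eq:L}, we conclude that
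\begin{equation}\label{eq:freeze}
|\Delta_j(\mathcal R-\mathcal L_{\tilde m}p)(Y)|\leq C\eps^2W_j(Y).
\end{equation}

\emph{Step 4: the pressure.} By \eqref{eq:local}, $\dist(\tilde m,m_*)\leq3\delta$. Lemmas \ref{lem:kernel} and \ref{lem:inverse} then give
\[
|\Delta_j(\mathcal L_{\tilde m}\mathcal Pf-f)(Y)|\leq C_0\delta\|f\|W_j(Y).
\]
Only packets with $|s-j\log2|\leq C$ contribute to the $j$-th block. For these, \eqref{eq:local} and the Lipschitz bound on $m$ give
\[
\dist(\tilde m,m(\eps s))\leq C\eps\log(2+2^j\rho(Y)).
\]
By \eqref{eq:packet}, $\mathcal L_{\tilde m}P_s=(\mathcal L_{\tilde m}-\mathcal L_{m(\eps s)})P_s$. The rapid decay of $P_s$ absorbs the logarithm and the ratio $e^{2\gamma s}/W_j(Y)$. So the integral in \eqref{eq:p} contributes at most $C\eps^2W_j(Y)$ to $\Delta_j\mathcal L_{\tilde m}p(Y)$. With \eqref{eq:freeze}, this proves the lemma.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
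Choose $\delta$ so small that Proposition \ref{prop:control} applies and $C_0\delta\leq\frac12$. Then let $\eps$ be small.

\subsection{The fixed point}
In the topology of distributions, $\mathcal B$ and $\mathcal E$ are convex, compact and metrizable. By Lemmas \ref{lem:slow} and \ref{lem:residual}, we have maps
\[
(\Psi_0',E'):\mathcal B\times\mathcal E\to\mathcal E,\qquad f-\mathcal R:\mathcal F\to\mathcal B.
\]

Both maps are continuous. Indeed, along a convergent sequence, $(g,m)$ converges locally uniformly. So $p$ converges weak-$*$ in time, with locally uniform bounds on all its spatial derivatives. The field $\mathsf b$, the trajectories and the functions $u,h$ are locally equicontinuous, and are uniquely determined by $p$ through integral equations with uniformly small tails. Hence they converge locally uniformly. Finally, $\mathcal R$ is linear in $(p,T)$.

In particular, $\mathcal F$ is closed. By Dugundji's theorem \cite{Du}, a continuous map from a closed subset of a metric space into a convex subset of a locally convex space extends continuously to the whole space, with values in the same convex set. Let $\mathcal G:\mathcal B\times\mathcal E\to\mathcal B$ be such an extension of $f-\mathcal R$.

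By the Schauder--Tychonoff theorem, the map $(\mathcal G,\Psi_0',E')$ has a fixed point in $\mathcal B\times\mathcal E$. The last two components show that this point lies in $\mathcal F$. The first component then gives $\mathcal R=0$, that is,
\begin{equation}\label{eq:poisson}
\Delta p+\partial_i\partial_kT_{ik}=0\qquad\text{on }\T^2\times(-\infty,0).
\end{equation}

\subsection{The constraint and smoothness}
Integrating \eqref{eq:layer} in $\theta$ gives
\[
\partial_t\overline h=-\div\overline{hu},\qquad\partial_t\overline{hu}=-\div(\overline hT)-\overline h\nabla p.
\]
With \eqref{eq:poisson}, these imply
\[
\partial_t^2\overline h=T:\nabla^2\overline h+(2\div T+\nabla p)\cdot\nabla\overline h.
\]
The matrix $T$ is uniformly positive definite, because $m_Y$ is close to $m_*$. So this is a linear wave equation. Its energy
\[
\int_{\T^2}\big(|\partial_t\overline h|^2+T\nabla\overline h\cdot\nabla\overline h\big)\,\dd x
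\]
tends to zero as $t\to-\infty$. By \eqref{eq:grad} and \eqref{eq:uh}, the supremum norms of $\nabla_{x,t}T$ and $\nabla p$ are integrable on $(-\infty,t]$ for each $t<0$. Gr\"onwall's inequality shows that the energy vanishes, so $\overline h\equiv1$.

Normalize $p$ to have mean zero in $x$. The functions $u,h$ are analytic in $x$ and locally Lipschitz in $t$. By \eqref{eq:poisson}, so is $p$. Differentiating \eqref{eq:layer} and \eqref{eq:poisson} repeatedly shows that all three are smooth in $(x,t)$.

Since $p$ decays exponentially as $t\to-\infty$, the real characteristics $x_0+Vt+o(1)$ depend smoothly on $(x_0,V)$. They define diffeomorphisms in $x_0$, by the bound on $\nabla_xu$. Hence $u$ and $h$ are also smooth in $\theta$, and they converge to $V_0$ and $1$ in every $C^k$ as $t\to-\infty$. Thus \eqref{eq:euler} defines a smooth solution of \eqref{eq:main}, and (1) holds.

\subsection{The blow-up}
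At $x=\Xi(y,t)$, the distribution of $v(x,\cdot,t)/U$ under $\dd z$ is $m_Y$. This measure is supported in $\{|a|\leq2\}$ and is within $3\delta$ of $m_*$. Therefore
\[
\tfrac12U\leq\|v(x,\cdot,t)\|_{L^1_z}\leq\|v(x,\cdot,t)\|_{L^\infty_z}\leq2U.
\]
For $|t|\leq1$, $U$ is comparable to $\rho^{-\gamma}$, and $|x|$ is comparable to $\rho^{-\gamma}|y|$. So $\rho$ is comparable to $|x|^{1/(1-\gamma)}+|t|$. This proves (2), and the statements about $L^\infty$ and $L^q$ follow.

Finally, along a sequence of times $t\to0^-$, the control $g(\eps s)$ equals a fixed positive multiple of $g_1$. The field $X_{g_1}[m]$ is close to the nonzero field $X_{g_1}[m_*]$. So \eqref{eq:Pi} shows that $\Pi(\cdot,s)$ has oscillation at least $\eps/C$ at these times. This is (3), and Theorem \ref{thm:main} is proved. \qed

\end{document}
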